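\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conjecture}[thm]{Conjecture}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pr}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ex}{ex}

\begin{document}

\title{Nematic order for hard rods and boards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider congruent hard convex particles in $\R^d$ whose orientations form one orbit of a finite group. We prove that they have a nematic phase whenever the excluded volume of differently oriented particles exceeds that of parallel ones by a large multiple of the logarithm of the aspect ratio. In three dimensions this gives the nematic phase of Zwanzig's 1963 model of hard rods and a biaxial nematic phase for hard boards, two problems left open by Disertori, Giuliani and Jauslin. The proof adapts the template argument by which Kahn and Park counted 4-colorings of the Hamming cube.
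\end{abstract}

\maketitle

\section{Introduction}

\subsection{Theorem and background}

Let $K$ be a convex body in $\R^d$, placed so that its John ellipsoid $E$ is centered at the origin; thus $E\sub K\sub dE$. Let $K_1,\ldots,K_q$ be the distinct images of $K$ under a finite group $G$ of orthogonal maps. A \emph{particle} is a pair $(x,i)$, standing for the body $x+K_i$, and two particles \emph{conflict} if their interiors meet. The hard-particle gas at activity $z$ is the Poisson process with intensity $z$ in each orientation, conditioned to have no conflicts. Its Gibbs measures are defined by the DLR equations.

Write $|\cdot|$ for volume and set
\[
v=|K-K|,\qquad V=\min_{i\ne j}|K_i-K_j|.
\]
Let $\kappa$ be the ratio of the longest to the shortest axis of $E$, or $2$ if that is larger.

\begin{thm}\label{main}
For all $d,q\ge2$ there is an $M$ such that if
\begin{equation}\label{range}
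\frac{M\log\kappa}{V}\le z\le\frac1{Mv},
\end{equation}
then the gas has Gibbs measures $\mu_1,\ldots,\mu_q$ with the following properties.
\begin{enumerate}
\item[(a)] Under $\mu_m$, orientation $m$ has density at least $z/2$, and each other orientation has density at most $ze^{-zV/M}$.
\item[(b)] Each $\mu_m$ is extremal, is invariant under all translations of $\R^d$, and has exponentially decaying correlations.
\end{enumerate}
\end{thm}

So there is orientational order and no positional order, which is what \emph{nematic} means. The cases of most interest are rectangular solids in $\R^3$ with sides parallel to the axes.

\begin{cor}\label{cor}
There is an absolute constant $M$ for which the following hold when $k\ge2$.
\begin{enumerate}
\item[(a)] Rods of size $1\times1\times k$ have three nematic phases if
\[ Mk^{-2}\log k\le z\le (Mk)^{-1}. \]
\item[(b)] Boards of size $1\times w\times k$, with $1<w<k$, have six biaxial nematic phases (in each, both the long and the short axes are aligned) if
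\[ \frac{M\log k}{\min\{kw^2,k^2\}}\le z\le\frac1{Mwk}. \]
\end{enumerate}
\end{cor}

Here $\kappa=k$. For rods $v=8k$ and $V=2(k+1)^2$, while for boards $v=8wk$ and $V=\Theta(\min\{kw^2,k^2\})$. The range in (b) is nonempty for $w=k^\alpha$, any $\alpha\in(0,1)$ and large $k$. The theorem applies equally to long spherocylinders, to thin discs, and to noncrystallographic sets of directions such as the six axes of an icosahedron.

\medskip\noindent
\emph{Some history}
\medskip

Onsager \cite{Ons} argued in 1949 that excluded volume alone should align long rods. Zwanzig \cite{Zw} introduced the model of Corollary~\ref{cor}(a) to test this, and predicted a transition at density of order $k^{-2}$. Biaxial phases were predicted by Freiser \cite{Fr} and Straley \cite{St}; see \cite{MVV} for the model of (b).

Most rigorous work has been in the plane. Bricmont, Kuroda and Lebowitz \cite{BKL} treated needles of zero width with finitely many directions, a relative of the Widom--Rowlinson model of \cite{Ru}. Ioffe, Velenik and Zahradn\'ik \cite{IVZ} treated lattice rods of variable length. Disertori and Giuliani \cite{DG} proved nematic order for $1\times k$ rods on $\Z^2$ when $k^{-2}\ll z\ll k^{-1}$. For attracting dimers see \cite{HL,JL}.

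The closest earlier result is that of Disertori, Giuliani and Jauslin \cite{DGJ}. For $1\times k^\alpha\times k$ boards in $\R^3$ with $\alpha>3/4$, they found a range of activities in which the short axes align and the long ones do not. They left open the existence of a rod-like nematic phase and of a biaxial phase, and as far as we know neither has been established since. Corollary~\ref{cor} supplies both. Onsager's problem with a continuum of orientations is not addressed here; see Section~\ref{more}.

\medskip\noindent
\emph{Heuristic and obstacle}
\medskip

A misaligned particle in an aligned gas needs a hole of volume at least $V$. This has probability about $e^{-zV}$, so one expects a contour argument to work when $zV$ is large.

The trouble is that the cost of an interface is tiny compared with the obvious errors. Take rods, and a cube of side $k$. Two orientations can meet along a plane parallel to both at a cost of only about $zk^2$, which may be as small as $M\log k$. But saying which of the $k$ layers of the cube holds which orientation can take $k$ bits. Also, ignoring the repulsion of parallel rods across one face changes the free energy by about $(zk^2)^2$. Both errors must be made proportional to the volume that a configuration actually wastes.

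Kahn and Park \cite{KP} met a difficulty of the first kind in counting 4-colorings of the Hamming cube. Their remedy was to pay first for a \emph{template}, a deliberately incomplete description of the flaws based on Sapozhenko's approximations \cite{Sap}. They then estimated the entropy that remains given the template, and showed that the saving exceeds the payment. (Peled and Spinka \cite{PS} use a related scheme on $\Z^d$.) We follow this plan, with the logarithm of a partition function in place of entropy. The main new ingredient is the construction of templates in Lemma~\ref{template}. In the second stage a Janson-type estimate does the work that Shearer's inequality does in \cite{KP}.

Section~\ref{setup} reduces the theorem to a contour bound. Section~\ref{tools} collects what is needed for its proof, which occupies Section~\ref{proof}.

\section{Setting up}\label{setup}

\subsection{Conventions}

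Positive constants $c$ (which may change from line to line) and implied constants depend only on $d$ and $q$. We take $M$ large in terms of all of them. Scale so that the shortest semi-axis of $E$ is $1$, let $E_i$ be the John ellipsoid of $K_i$, and set
\[
D=zV,\qquad\theta=2zv,\qquad R=2d\kappa,\qquad L=\kappa^{d+2}.
\]
Conflicting particles have centers within distance $R$. By \eqref{range}, $\theta\le2/M$, $z=O(1)$ and $M\log\kappa\le D=O(\kappa^d)$. In particular $\kappa$ is large, and any quantity $\kappa^{O(1)}e^{-cD}$ is small.

For a bounded Borel set $\cD$ of particles, let $Z(\cD)$ be the sum over $n\ge0$ of $z^n/n!$ times the volume of the conflict-free $n$-tuples from $\cD$. Let $\mu_\cD$ be the corresponding probability measure. A particle \emph{fits} a configuration if it conflicts with none of its particles. A \emph{chain} is a sequence of distinct particles in which consecutive ones conflict. An \emph{$i$-particle} has orientation $i$, and a particle is \emph{in} a set if its center is.

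Tile $\R^d$ by half-open cubes of side $L$, called \emph{boxes}, and identify these with the points of $\Z^d$. Distance, adjacency and connectivity of boxes refer to the $\ell_\infty$ metric. We identify a set $\Gamma$ of boxes with its union, write $\#\Gamma$ for its number of boxes, and write $\Gamma^{+r}$ for the set of boxes within distance $r$ of it. Call $\Gamma$ \emph{full} if it is finite and has connected complement.

An \emph{$m$-system} is a pair $(Y,\Lambda)$, where $\Lambda$ is the intersection of a full set of boxes with a convex Borel set, and $Y$ is a bounded Borel set containing every box within distance $d+1$ of a box meeting $\Lambda$. It permits $m$-particles in $Y$ and all other particles in $\Lambda$. Its partition function is $Z_m(Y,\Lambda)$, and $Z_m(Y)=Z_m(Y,\emptyset)$.

Given a configuration of an $m$-system, call a box $b$
\begin{itemize}
\item \emph{$m$-good} if all particles in $b^{+d}$ have orientation $m$;
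\item \emph{$i$-good}, for $i\ne m$, if all particles in $b^{+d}$ have orientation $i$ and $b$ contains at least one.
\end{itemize}
Adjacent good boxes are good for the same orientation. The remaining boxes are \emph{bad}, and the components of the set of bad boxes are \emph{contours}. A contour is \emph{external} if it is adjacent to the infinite component of the good boxes, all of which are $m$-good.

\subsection{Main lemma}

Call a system \emph{stable} if for every finite set $\Gamma$ of boxes,
\[
\pr(\Gamma\text{ is a union of external contours})\le e^{-c_0D\#\Gamma}.
\]
The constant $c_0=c_0(d,q)>0$ is fixed in Section~\ref{sum}.

\begin{lemma}\label{stable}
Every system is stable.
\end{lemma}

Stability is used through the next lemma, proved in Section~\ref{stablesec}.

\begin{lemma}\label{local}
Let $\omega,\omega'$ be independent samples from two stable $m$-systems, the first being $(Y,\Lambda)$, and let $b$ be a box.
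\begin{enumerate}
\item[(a)] With probability at least $1-e^{-cD}$, all particles of $\omega$ in $b$ have orientation $m$.
\item[(b)] For $r\ge3$, the probability that $\omega\cup\omega'$ has a chain from $b$ to a box at distance at least $r$ is at most $e^{-cDr}$.
\item[(c)] If $j\ne m$ and $Y$ contains the ball of radius $R$ about $x$, then $(x,j)$ fits $\omega$ with probability at most $e^{-cD}$.
\end{enumerate}
\end{lemma}

We also need van den Berg's exchange argument \cite{vdB}. Let $\omega,\omega'$ be independent with laws $\mu_\cD,\mu_{\cD'}$, and let $\mathcal T$ be a set of particles. Let $\mathcal C$ be the union of the components of the conflict graph on $\omega\cup\omega'$ that meet $\mathcal T$. On the event $\mathcal C\sub\cD\cap\cD'$, exchanging $\omega\cap\mathcal C$ with $\omega'\cap\mathcal C$ is a measure-preserving involution. Hence the laws of $\omega\cap\mathcal T$ and $\omega'\cap\mathcal T$ differ in total variation by at most
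\begin{equation}\label{swap}
\pr(\omega\cup\omega'\text{ has a chain from $\mathcal T$ to }\cD\triangle\cD').
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $m$-systems whose sets $\Lambda$ are balls exhausting $\R^d$. By \eqref{swap} and Lemmas~\ref{stable} and~\ref{local}(b), their measures converge in total variation on bounded sets. The limit $\mu_m$ does not depend on the choice of systems, so it is translation invariant. It is Gibbs because the interaction has finite range.

The density of $j$-particles is $z$ times the probability that $(0,j)$ fits. That probability is at most $e^{-cD}$ for $j\ne m$, by Lemma~\ref{local}(c). For $j=m$ it is at least $1-zv-2^de^{-cD}$, by Lemma~\ref{local}(a). This gives (a).

Let $F$ be the indicator of an event determined by the particles in a bounded set $Q$. Let $F'$ be one determined by the particles at distance at least $r$ from $Q$. In a finite system their covariance is $\E[(F(\omega)-F(\omega'))F'(\omega)]$. Exchanging the components that meet $Q$ reverses the sign of the integrand, unless one of them reaches distance $r$. So by Lemma~\ref{local}(b) the covariance is at most $C_Qe^{-cDr/L}$ in absolute value, with $C_Q$ independent of $r$, of the events and of the system. This bound passes to $\mu_m$. It implies that $\mu_m$ has trivial tail, and so is extremal.
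\end{proof}

\section{Tools}\label{tools}

\subsection{Sets of boxes}

Two standard facts are needed. First, a given box lies in at most $e^{O(s)}$ connected sets of $s$ boxes. The second is the connectivity of boundaries (see \cite{Tim} or \cite[Chapter 7 and Appendix B]{FV}).

\begin{lemma}\label{top}
If a set $U$ of boxes and its complement are connected, and one of them is finite, then the set $\partial U$ of boxes of $U$ adjacent to the complement is connected.
\end{lemma}

If $U$ is a component of the complement of a contour, then $\partial U$ is connected and good, so it has a single orientation. Distinct external contours lie in the infinite components of each other's complements. Hence if $\Gamma$ is any nonempty union of external contours, each component $U$ of its complement has a \emph{label} $i$ such that all boxes of $\partial U$ are $i$-good. In an $m$-system the infinite component has label $m$.

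\subsection{Hard particles}

The $n$-point correlation functions of $\mu_\cD$ are at most $z^n$. Those of the union of two independent samples are therefore at most $(2z)^n$.

Suppose $\cD$ permits $i$-particles throughout $A\sub\R^d$, and permits no other orientation within distance $R$ of $A$. Then
\begin{equation}\label{void}
\mu_\cD(\text{no particle in }A)\le e^{-z|A|/2}.
\end{equation}
To see this, raise the activity on $A$ from $0$ to $z$. The derivative of $\log Z$ is $\int_A\pr((x,i)\text{ fits})\,dx\ge(1-zv)|A|$.

The next lemma is a simple case of Janson's inequality \cite{Jan}, except that it assumes only \eqref{void}.

\begin{lemma}\label{janson}
Let $(A_r)$ and $(A'_r)$ each be a finite family of disjoint sets of volume at most $\beta/z$, where $\beta\ge2$. Let $\xi,\xi'$ be independent point processes. Suppose that $\xi$ misses each union $A$ of $A_r$'s with probability at most $e^{-z|A|/2}$, and similarly for $\xi'$ and the $A_r'$'s. Then
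\[
\pr(\text{for no $r$ does $\xi$ meet $A_r$ and $\xi'$ meet }A'_r)\le\exp\Big[-\frac{z^2}{12\beta}\sum_r|A_r||A'_r|\Big].
\]
\end{lemma}

\begin{proof}
Put $a_r=z|A_r|/2$ and $a'_r=z|A'_r|/2$. Conditioning on $\xi'$ and then expanding the product bounds the probability by
\[
\E\prod_r\big(e^{-a_r}+(1-e^{-a_r})\mathbf 1_{\{\xi'\cap A'_r=\emptyset\}}\big)\le\prod_r\big(1-(1-e^{-a_r})(1-e^{-a'_r})\big).
\]
For $a\le a'$ we have $1-(1-e^{-a})(1-e^{-a'})\le\exp[-aa'/(3(1+a'))]$. (If $a\le2$ use $1-e^{-x}\ge x/(1+x)$; otherwise use $2e^{-a}\le e^{-a/3}$.) Finally $1+a'\le\beta$.
\end{proof}

We next compare the gas of a single orientation in different regions. For bounded $S$ let $\varphi_S(x)$ be the integral over $s\in[0,z]$ of the probability that $(x,i)$ fits the gas of $i$-particles in $S$ at activity $s$. Then $\log Z_i(S)=\int_S\varphi_S$. Let $\zeta_n$ be a sum of $n$ independent uniform points of $K_i-K_i$. Counting chains in \eqref{swap} gives
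\begin{equation}\label{phi}
|\varphi_S(x)-\varphi_{S'}(x)|\le z\sum_{n\ge1}\theta^n\,\pr(x+\zeta_n\in S\triangle S').
\end{equation}
So $\varphi_S(x)$ has a limit $p\in[z/2,z]$ as $S\uparrow\R^d$, and \eqref{phi} remains true with $\varphi_{\R^d}=p$. The pressure $p$ depends on neither $x$ nor $i$.

\subsection{Tiles and cells}

Each orientation, and each pair of orientations, needs its own grid. Set $\gamma=1/(12d)$. Tile $\R^d$ by half-open cubes of side $\gamma/\sqrt d$, and apply a linear map taking the unit ball to $E_i$. The images are the \emph{$i$-tiles}. They have volume $\Theta(v)$, and two points of one tile differ by an element of $\gamma E_i$.

\begin{lemma}\label{cells}
For each pair $i\ne j$ there is a lattice tiling of $\R^d$ by half-open parallelepipeds, the \emph{$ij$-cells}, of volume $V_{ij}\ge cV$. With distances between cells measured in the $\ell_\infty$ metric of the lattice, it has these properties.
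\begin{enumerate}
\item[(a)] Points differing by an element of $\gamma E_i\cup\gamma E_j$ lie in cells at distance at most $1$.
\item[(b)] An $i$-particle and a $j$-particle in cells at distance at most $10$ conflict.
\item[(c)] A translate of an $i$-tile meets a $j$-tile in volume $O(v^2/V_{ij})$.
\item[(d)] The edge vectors of a cell lie in $\gamma E_i\cup\gamma E_j$, with at least one in each of these two sets.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose linear coordinates in which $E_i$ is the unit ball and $E_j$ has semi-axes $\lambda_1,\ldots,\lambda_d$ along the coordinate axes. Then $\prod\lambda_h=1$. Put $\ell_h=\max\{1,\lambda_h\}$ and use cells with sides $\gamma\ell_h$. This gives (a). It gives (d) because some $\lambda_h$ is at most $1$ and some $\lambda_h$ is at least $1$.

The set $\Pi=\prod[-\ell_h,\ell_h]$ satisfies $E_i\cup E_j\sub\Pi\sub\sqrt d\,(E_i+E_j)$. This gives (b), and $V\le|2d\Pi|=O(V_{ij})$. The intersection in (c) lies in a translate of $E_i\cap E_j$. Its volume is therefore $O(v\prod\min\{1,\lambda_h\})=O(v/\prod\ell_h)=O(v^2/V_{ij})$.
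\end{proof}

Tiles and cells have diameter $O(\kappa)$, far smaller than $L$.

\subsection{Stable systems}\label{stablesec}

\begin{proof}[Proof of Lemma~\ref{local}]
Let $\mathcal A$ be a set of $s$ boxes. Summing the stability bound over those $\Gamma\supseteq\mathcal A$ whose components all meet $\mathcal A$ gives
\[
\pr(\text{the external contours of $\omega$ cover }\mathcal A)\le e^{-c_0Ds/2}\Big(1+\sum_{n\ge1}e^{O(n)-c_0Dn/2}\Big)^s\le e^{-cDs}.
\]
Put $h=\lfloor L/(2R)\rfloor$, so that $h\ge2D$. Call a box \emph{long} if a chain of $h+1$ $m$-particles of $\omega\cup\omega'$ starts in it. Such chains from boxes at distance at least $3$ are disjoint. So all boxes of $\mathcal A$ are long with probability at most $(2zL^d\theta^h)^{s/3^d}\le e^{-cDs}$.

\emph{Mark} the long boxes and the boxes of external contours of $\omega$ or $\omega'$. If all boxes of $\mathcal A$ are marked then a third of them are marked for the same reason, so this too has probability at most $e^{-cDs}$. Let $N$ be the complement of the infinite component of the unmarked boxes. A box that fails to be $m$-good in $\omega$ or $\omega'$ lies in $N$, since any path from it to infinity meets an external contour.

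Suppose $b$ lies in a component $U$ of $N$ with diameter at least $r\ge0$. By Lemma~\ref{top}, $\partial U$ is a connected set of $s>r$ marked boxes, and it lies within distance $s$ of $b$. There are $e^{O(s)}$ such sets, so this event has probability at most $e^{-cD(r+1)}$. Taking $r=0$ gives (a).

For (b), take any particle on the chain. One end of the chain is at distance at least $L$ from it, so we can follow the chain from it for $h$ steps, staying within distance $L/2$. Either its box is long, or there is a particle of orientation other than $m$ in that box or an adjacent one. In both cases the box is in $N$. So the whole chain lies in one component of $N$, and (b) follows.

For (c), part (a) lets us condition on the absence of orientations other than $m$ within $2R$ of $x$. Now apply \eqref{void} to the set of centers of $m$-particles conflicting with $(x,j)$, which has volume at least $V$.
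\end{proof}

A region is not usually invariant under $G$, so its partition functions in different phases are not equal. As in Pirogov--Sinai theory \cite{PiS,Zah}, we show that they agree up to a boundary term.

\begin{lemma}\label{interior}
There is a function $f$, independent of $m$, with the following property. Let $(Y,I)$ be an $m$-system with $I$ a full set of boxes, and suppose that all $m$-systems with $\Lambda\sub I$ are stable. Then, with $r(x)=\dist(x,\R^d\sm I)$,
\[
\Big|\log\frac{Z_m(Y,I)}{Z_m(Y)}-\int_If(r(x))\,dx\Big|\le\int_Ie^{-cD(1+r(x)/L)}\,dx.
\]
\end{lemma}

\begin{proof}
Let $n_m$ be the image of a fixed unit vector under an element of $G$ taking $K_1$ to $K_m$. Put $H_x=\{y:\langle y-x,n_m\rangle<0\}$. Enlarge $\Lambda$ from $\emptyset$ to $I$ by sweeping a hyperplane in direction $n_m$. Singling out the last particle of orientation other than $m$ gives
\[
\log\frac{Z_m(Y,I)}{Z_m(Y)}=\int_Iz\sum_{j\ne m}\pr_{(Y,I\cap H_x)}((x,j)\text{ fits})\,dx.
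\]
Define $f(r)$ to be the same integrand for the system $(B(x,r+3d^2L),\,B(x,r)\cap H_x)$, where $B(x,r)$ is the open ball. By symmetry it depends on neither $x$ nor $m$.

For $r=r(x)$ both systems are stable, and they permit the same particles in $B(x,r)$. If $r\ge10dL$, then \eqref{swap} and Lemma~\ref{local}(b) bound the difference of the integrands by $e^{-cDr/L}$. For smaller $r$ both integrands are at most $e^{-cD}$, by Lemma~\ref{local}(c).
\end{proof}

\section{Proof}\label{proof}

\subsection{Preparation}

We prove Lemma~\ref{stable} by induction on the number of boxes meeting $\Lambda$. If $\Lambda=\emptyset$ there are no contours. Renumbering orientations, fix a $1$-system $(Y,\Lambda)$ and a nonempty $\Gamma$.

Specify the labels of the components of the complement of $\Gamma$, and which boxes of $\Gamma$ contain no particle. There are $e^{O(\#\Gamma)}$ choices. Let $\cE$ be the event that $\Gamma$ is a union of external contours with these data. We may assume $\cE$ has positive probability.

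Let $U_i$ be the union of the components with label $i$. For $i\ne1$ put $I_i=U_i\sm\Gamma^{+(d+1)}$, and set
\[
I=\bigcup_{i\ne1}I_i,\qquad W=\Gamma^{+1}\cup\bigcup_{i\ne1}U_i.
\]
On $\cE$, for every $i$, there are only $i$-particles in $U_i\cap\Gamma^{+(d+1)}$ and in the boxes of $\Gamma$ adjacent to $U_i$. The sets $I_i$ and $I$ are full, since each component of $\Gamma$ is adjacent to the infinite component of its complement. We claim that
\begin{equation}\label{inside}
I\sub\Lambda\quad\text{and}\quad W\sub Y.
\end{equation}

Write $\Lambda=F\cap Q$ with $F$ full and $Q$ convex. For $i\ne1$, each box of $\partial U_i$ contains an $i$-particle, so it meets $\Lambda$. Since $F$ is full, $U_i\sub F$. If $x\in I_i\sm Q$, choose a unit vector $n$ with $\langle y-x,n\rangle\le0$ for all $y\in Q$. The ray from $x$ in direction $n$ enters a box of $\partial U_i$ after traveling at least $dL$. That box has diameter $\sqrt d\,L$, so it misses $Q$, a contradiction. This gives the first inclusion. The second follows because every box of $\Gamma$, and of $U_i\sm I_i$ for $i\neq 1$, is within distance $d$ of a box meeting $\Lambda$.

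If $I\ne\emptyset$, then fewer boxes meet $I$ than $\Lambda$. So by induction Lemma~\ref{interior} applies to $I$ and to each $I_i$.

A template will be a list of sets $S_i$ to which the $i$-particles in $\Gamma$ are confined. Volume covered by no $S_i$ yields a saving. We cannot afford to make the $S_i$ disjoint. For example, a sea of rods of one orientation may contain crossing thin sheets of the other two, and recording how these sheets avoid each other costs more than they waste. So we allow $S_i$ and $S_j$ to overlap where both are sparse. Lemma~\ref{janson} will more than pay for such overlaps.

\subsection{Covers}

For a configuration in $\cE$, let $X_i$ be the union of $U_i$ and the set of centers of $i$-particles in $\Gamma$. By Lemma~\ref{cells}(b), and since $U_i$ is at distance at least $L$ from $X_j$ for $j\ne i$,
\begin{equation}\label{apart}
\text{$X_i$ and $X_j$ do not meet $ij$-cells at distance at most $10$ from each other.}
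\end{equation}
Let $B_i$ be the union of the $i$-tiles that meet $\Gamma\cup U_i$ and miss the central cube of side $L/2$ of every empty box of $\Gamma$. It depends only on the data already fixed.

A \emph{cover} of the configuration is a tuple $S=(S_1,\ldots,S_q)$ in which $S_i$ is a union of $i$-tiles and $X_i\sub S_i\sub B_i$. There are finitely many. For a cell $C$ write $s_i(C)=|S_i\cap C|/|C|$. Define
\[
u(S)=\Big|\R^d\sm\bigcup_iS_i\Big|,\qquad g(S)=\sum_{i<j}V_{ij}\sum_{C,C'}s_i(C)s_j(C'),\qquad t(S)=u(S)+g(S),
\]
where the inner sum is over ordered pairs of $ij$-cells at distance at most $3$. All contributions to $t(S)$ come from within $O(\kappa)$ of $\Gamma$. Both the cost and the saving will be measured against $t(S)$.

\begin{lemma}\label{shift}
There is a constant $C_1$ such that every cover satisfies
\begin{equation}\label{excess}
-u(S)\le\ex(S):=\int\Big(\sum_i\mathbf 1_{S_i}-1\Big)\le-u(S)+C_1g(S).
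\end{equation}
Moreover, if $n\ge1$ and $y\in nE_i$, then
\begin{equation}\label{perim}
|S_i\triangle(S_i-y)|=O(n\,t(S)).
\end{equation}
For the part of $S_i\triangle(S_i-y)$ in a given set, it suffices to count the contributions to $t(S)$ from within $O(n\kappa)$ of that set.
\end{lemma}

\begin{proof}
Let $y\in\gamma E_i$ and $j\ne i$, and let $C$ be an $ij$-cell. Suppose $x\in C\cap S_i$ and $x+y\in S_j$. The $i$-tile of $x$ lies in cells within distance $1$ of $C$, and the $j$-tile of $x+y$ lies in cells within distance $2$. Counting pairs of tiles and using Lemma~\ref{cells}(c), we get
\[
|C\cap S_i\cap(S_j-y)|=O(V_{ij})\sum_{\dist(C',C)\le1}s_i(C')\sum_{\dist(C'',C)\le2}s_j(C'').
\]
Summing over $C$ gives $|S_i\cap(S_j-y)|=O(g(S))$. With $y=0$ this gives \eqref{excess}.

If $x\in S_i$ and $x+y\notin S_i$, then $x+y$ is uncovered or lies in some other $S_j$. Applying this to $\pm y$ gives \eqref{perim} for $y\in\gamma E_i$. A general $y$ is a sum of $O(n)$ such vectors. All of these estimates are local, which gives the last assertion.
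\end{proof}

Fix a small constant $\delta=\delta(d,q)\le1/(6q)$. Its two other requirements appear at \eqref{half} and \eqref{Jbound}, and involve only constants independent of $\delta$. Call a cover \emph{tidy} if for all $i\ne j$ and all $ij$-cells $C$,
\begin{equation}\label{tidy}
s_i(C)\ge\delta\ \Longrightarrow\ S_j\text{ meets no cell within distance $3$ of }C.
\end{equation}
By \eqref{apart}, taking just the $i$-tiles that meet $X_i$ gives a tidy cover.

\begin{lemma}\label{lower}
Every tidy cover has $t(S)\ge cV\#\Gamma$.
\end{lemma}

\begin{proof}
For $b\in\Gamma$ let $t_b$ be the contribution to $t(S)$ from $b^{+(d+2)}$. It is enough to show $t_b\ge cV$. If $b$ is empty, its central cube is uncovered and we are done. Otherwise, since $b$ is bad, two of the sets $X_i$ meet $b^{+d}$.

We may assume half of $b$ is covered, so some $S_i$ covers a fraction $1/(2q)$ of it. Choose $j\ne i$ and an $ij$-cell $C$ meeting $X_j\cap b^{+d}$. Then $s_i(C)<\delta\le1/(6q)$ by \eqref{tidy}, while some $ij$-cell $C'$ meeting $b$ has $s_i(C')\ge1/(3q)$. So it suffices to prove
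\begin{equation}\label{osc}
|s_i(C)-s_i(C')|=O(t_b/V).
\end{equation}

Consider the lattice of $ij$-cells in $b^{+(d+1)}$. Let $y$ be an edge vector lying in $\gamma E_i$. By Lemma~\ref{shift}, the total variation of $s_i$ over lattice edges in direction $y$ is $O(t_b/V)$. Over the other lattice edges it is $O(\kappa t_b/V)$, because $E_j\sub\kappa E_i$.

Join $C$ to $C'$ by a monotone lattice path within $O(\kappa)$ of the segment between their centers. Its translates by $0,y,\ldots,\lceil\kappa\rceil y$ stay in $b^{+(d+1)}$, and share no edges except in direction $y$. So along one of them $s_i$ has variation $O(t_b/V)$. The ends of that translate are joined to $C$ and $C'$ by edges in direction $y$, and \eqref{osc} follows.
\end{proof}

\subsection{Templates}

Like Sapozhenko's, our construction makes a rough approximation and then improves it greedily. The rough step rests on one observation: the density of a low-$t$ cover may vary wildly between $ij$-cells in most directions, but there is one direction in which it cannot.

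\begin{lemma}\label{template}
There is a set $\mathcal J$ of size $\kappa^{O(1)}\#\Gamma$ such that each configuration in $\cE$ has a tidy cover $S$ that is determined by a subset of $\mathcal J$ of size $O(t(S)/V)$.
\end{lemma}

These covers are our \emph{templates}.

\begin{proof}
Let $\mathcal J$ consist of two copies of the set of triples $(i,j,C)$, where $i\ne j$ and $C$ is an $ij$-cell meeting $\Gamma^{+1}$. Given a configuration, let $A$ be a tidy cover with $t(A)$ minimum, and write $a_i(C)$ for its densities.

\smallskip\noindent
\emph{First step.} For each ordered pair $(i,j)$ fix an edge vector $y\in\gamma E_i$ of the $ij$-cells. By \eqref{perim},
\[
\sum_C|a_i(C)-a_i(C+y)|=O(t(A)/V).
\]
Average over thresholds $\tau\in[\delta,2\delta]$. For some $\tau$, the set $Q_{ij}=\{C:a_i(C)\ge\tau\}$ contains exactly one of $C,C+y$ for only $O(t(A)/V)$ cells $C$. Record these cells, using the first copy of the triples. They determine $Q_{ij}$, since far out along any line $a_i$ is $1$ if $i=1$ and $0$ otherwise.

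Let $A'_j$ be the union of those tiles of $B_j$ which, for every $i\ne j$, meet no $ij$-cell within distance $2$ of $Q_{ij}$. Then $A'$ is determined by the record, and $A_j'\supseteq A_j$ because $A$ is tidy.

Let $T$ be a tile of $A'_j$ and let $i\ne j$. The $i$-tiles meeting $T$ lie in at most $5^d$ cells, none in $Q_{ij}$. So $O(\delta V_{ij}/v)$ of them belong to $A_i$, with implied constant independent of $\delta$. For small $\delta$, Lemma~\ref{cells}(c) now gives
\begin{equation}\label{half}
|T\cap A_i|\le|T|/(2q).
\end{equation}
Hence at least half of each tile of $A'_j\sm A_j$ is left uncovered by $A$. So $|A'_j\sm A_j|\le2u(A)$, and by \eqref{excess},
\begin{equation}\label{rough}
\ex(A')\le C_1g(A)+2q\,u(A).
\end{equation}

\smallskip\noindent
\emph{Second step.} Start with $S=A'$. While some triple $(i,j,C)$ violates \eqref{tidy}, take the first such triple in a fixed order and proceed as follows.
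\begin{itemize}
\item If $X_i$ meets a cell within distance $1$ of $C$, delete from $S_j$ all tiles meeting cells within distance $3$ of $C$. Record nothing.
\item Otherwise delete from $S_i$ all tiles meeting $C$, and record the triple, using the second copy.
\end{itemize}
By \eqref{apart} and Lemma~\ref{cells}(a), $S$ remains a cover. No triple is treated twice, so the process stops, at a tidy cover $S$. The process can be replayed from $A'$ and the set of recorded triples.

Each recorded deletion lowers $\ex(S)$ by at least $\delta V_{ij}$. By \eqref{excess} and \eqref{rough} there are thus $O((t(A)+u(S))/V)$ of them. Finally $t(A)\le t(S)$ by the choice of $A$, so the whole record has size $O(t(S)/V)$.
\end{proof}

\subsection{Particles}

Condition on the configuration outside $W$. It affects only particles within $R$ of the complement of $W$. These lie in $U_1\cap\Gamma^{+1}$, so on $\cE$ they have orientation $1$. Let $Y_0$ be the set of $x\in W$ for which $(x,1)$ fits the outside configuration. By \eqref{inside}, the conditional partition function is at least $Z_1(Y_0,I)$.

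Fix a template $S$, and write $t,u,g$ for $t(S),u(S),g(S)$. If a configuration in $\cE$ has cover $S$, its restriction to $W$ is a union of configurations of the $1$-system $(Y_0\cap S_1,\emptyset)$ and the $i$-systems $(S_i,I_i)$, $i\ne1$. These $q$ systems permit disjoint sets of particles. Let $J$ be the probability that independent samples from them have no conflicts with one another. The conditional probability that $\cE$ occurs with cover $S$ is then at most
\begin{equation}\label{ratio}
J\cdot\frac{Z_1(Y_0\cap S_1)\prod_{i\ne1}Z_i(S_i,I_i)}{Z_1(Y_0,I)}.
\end{equation}
We estimate this in three parts.

\medskip\noindent
\underline{Interiors}. The sets $I_i$ are separated from each other, so the main terms from Lemma~\ref{interior} cancel between numerator and denominator. For $n\ge1$, the points of $I$ with $r(x)\le nL$ lie within $O(nL)$ of $\Gamma$. So the errors total $O(L^d\#\Gamma\sum_{n\ge1}n^de^{-cDn})$, and
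\begin{equation}\label{part1}
\sum_{i\ne1}\log\frac{Z_i(S_i,I_i)}{Z_i(S_i)}-\log\frac{Z_1(Y_0,I)}{Z_1(Y_0)}\le\#\Gamma.
\end{equation}

\medskip\noindent
\underline{Parallel particles}. Since $\zeta_n\in2dnE_i$, \eqref{phi} and \eqref{perim} give, for $i\ne1$,
\[
\log Z_i(S_i)\le p|S_i|+z\sum_{n\ge1}\theta^n\,\E|S_i\sm(S_i-\zeta_n)|\le p|S_i|+O(\theta zt).
\]
For $i=1$ put $P=\R^d\sm S_1$. This is a subset of $Y_0$ at distance at least $L-R$ from the complement of $Y_0$. We have
\[
\log\frac{Z_1(Y_0\cap S_1)}{Z_1(Y_0)}=-\int_P\varphi_{Y_0}+\int_{Y_0\sm P}(\varphi_{Y_0\sm P}-\varphi_{Y_0}).
\]
The last integral is $O(\theta zt)$, again by \eqref{phi} and \eqref{perim}. If $x\in P$ and $x+\zeta_n\notin Y_0$, then $n\ge L/R-1$ and $x$ is within $nR$ of $\Gamma$. Hence
\[
\int_P|\varphi_{Y_0}-p|\le z\,\#\Gamma\sum_{n\ge L/R-1}\theta^n(L+2nR)^d\le\#\Gamma.
\]
Now $\sum_{i\ne1}|S_i|-|P|=\ex(S)$ and $z/2\le p\le z$. So \eqref{excess} yields
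\begin{equation}\label{part2}
\log\frac{Z_1(Y_0\cap S_1)\prod_{i\ne1}Z_i(S_i)}{Z_1(Y_0)}\le-\frac{zu}2+C_1zg+O(\theta zt)+\#\Gamma.
\end{equation}

\medskip\noindent
\underline{Crossing particles}. Split $g$ into $\binom q27^d$ parts according to $i$, $j$ and the offset between $C$ and $C'$. Take the largest part $g'$. Apply Lemma~\ref{janson} to the pairs $(S_i\cap C,\,S_j\cap C')$ that contribute positively to it.

These sets are within $O(\kappa)$ of $\Gamma$, so they are far from $I$ and from the complement of $Y_0$, and \eqref{void} applies in the $i$th and $j$th systems. By \eqref{tidy} each has volume at most $\delta V_{ij}$, so we may take $\beta=\delta zV_{ij}\ge2$. If both sets of a pair are occupied then there is a conflict, by Lemma~\ref{cells}(b). Therefore, for small $\delta$,
\begin{equation}\label{Jbound}
J\le\exp[-zg'/(12\delta)]\le\exp[-(C_1+1)zg].
\end{equation}

\subsection{Adding up}\label{sum}

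Since $\theta\le2/M$, combining \eqref{part1}--\eqref{Jbound} bounds \eqref{ratio} by
\[
\exp[-z\,t(S)/4+2\#\Gamma].
\]
Let $n(S)$ be the size of the record that determines $S$. Lemmas~\ref{lower} and~\ref{template} give
\[
z\,t(S)/4\ge c_1D(\#\Gamma+n(S)),
\]
with a constant $c_1>0$ that does not involve $c_0$. Distinct templates have distinct records, so summing over templates gives
\[
\pr(\cE)\le e^{(2-c_1D)\#\Gamma}(1+e^{-c_1D})^{\kappa^{O(1)}\#\Gamma}\le e^{(3-c_1D)\#\Gamma}.
\]
Summing over the $e^{O(\#\Gamma)}$ choices of labels and empty boxes shows that $(Y,\Lambda)$ is stable with $c_0=c_1/2$. This completes the induction and proves Lemma~\ref{stable}.\qed

\section{Lower densities and more orientations}\label{more}

For Zwanzig's rods the Gibbs measure is unique when $zk^2$ is below a small constant, by the usual low-activity arguments. So Corollary~\ref{cor}(a) locates the onset of order to within a factor $O(\log k)$. The logarithm pays for naming a cell within a box, and makes most boxes entirely free of misaligned particles. A similar logarithm appears in the bound of Hadas and Peled \cite{HP} for the hard-core model on $\Z^d$, and was removed by Keevash \cite{Kee}. We expect that it is unnecessary here too.

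\begin{conjecture}
Theorem~\ref{main} holds with \eqref{range} replaced by $M/V\le z\le1/(Mv)$.
\end{conjecture}

Our phases each have a single dominant orientation. The theorem therefore says nothing about the uniaxial phases of $1\times k^\alpha\times k$ boards with $0<\alpha<1$, in which two orientations share the space; for these \cite{DGJ} remains the best result we know.

Transitivity of $G$ was used to cancel the volume terms in \eqref{part1}. The construction of templates needs no such symmetry. For an arbitrary finite set of orientations one would expect exponentially small differences of free energy to select the stable phases, but we have not proved this. Onsager's original model, with its continuous symmetry, seems to be beyond contour arguments altogether.

\end{document}
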